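# Sharpness of the phase transition for Ising, Potts and random-cluster models with quenched disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the random-cluster model on $\mathbb Z^d$ with cluster weight $q\ge1$ and frozen i.i.d. ferromagnetic couplings of arbitrary law, allowing bond and site dilution. We prove that connection probabilities and cluster sizes decay exponentially at every temperature above the critical one. Thus disordered Ising and Potts ferromagnets have exponentially decaying correlations throughout the Griffiths phase. We deduce the Fisch–Kinzel–Domany formula for the critical point of the planar random-bond Potts model. On every transitive graph we show that the subcritical cluster size has finite moments of all orders.

## 1. Introduction

### 1.1 The model

Fix $q\ge1$. For a finite graph $H$, possibly with multiple edges, and edge weights $v_e\ge0$, the random-cluster measure is
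$$\phi_{H,v}(\omega)=\frac1{Z(v)}\,q^{\mathsf c(\omega)}\prod_{e\in\omega}v_e ,\qquad \omega\subset E(H),$$
where $\mathsf c(\omega)$ is the number of clusters. Edges of $\omega$ are called open. For $B\subset V(H)$, we write $\phi^B_{H,v}$ and $Z^B(v)$ when $B$ is *wired*, that is, treated as a single vertex in computing $\mathsf c(\omega)$. Connections always refer to open paths in $H$. The cluster of $x$ is $\mathcal C_x$, and $\mathcal C_B=\bigcup_{x\in B}\mathcal C_x$.

Let $G=(V,E)$ be an infinite, connected, vertex-transitive graph with finite degree $\Delta$ and origin $o$. The couplings are
$$J_{xy}=\xi_x\,\xi_y\,Y_{xy},\qquad xy\in E .$$
The $Y_e$ are i.i.d. in $[0,\infty)$ and not almost surely zero. The $\xi_x$ are i.i.d. Bernoulli variables of parameter $\rho\in(0,1]$, independent of $Y$. **No other assumption is made on the disorder.** The case $\rho=1$ covers random bonds and bond dilution, and $Y\equiv1$ is site dilution. We write $\mathbb E$ for the average over $J$.

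For $\beta>0$ put $v_e(\beta)=e^{\beta J_e}-1$. Let $\phi^0_v$ and $\phi^1_v$ be the free and wired infinite-volume measures. For $\#\in\{0,1\}$ and real $n>0$, set
$$\Phi^\#_\beta=\mathbb E\,\phi^\#_{v(\beta)},\qquad \psi^\#_n(\beta)=\Phi^\#_\beta(|\mathcal C_o|\ge n),\qquad \beta^\#_c=\inf\{\beta:\Phi^\#_\beta(|\mathcal C_o|=\infty)>0\}.$$
The disorder is quenched: its law is not reweighted by the partition function.

On $\mathbb Z^d$, let $\Lambda_n=\{-n,\dots,n\}^d$, $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$ and
$$\theta_n(\beta)=\mathbb E\,\phi^{\partial\Lambda_n}_{\Lambda_n,v(\beta)}(0\leftrightarrow\partial\Lambda_n).$$

### 1.2 Results

**Theorem 1.** *Let $G=\mathbb Z^d$ with $d\ge2$, and let $q\ge1$. Then $\beta_c^0=\beta_c^1=:\beta_c$. For every $\beta<\beta_c$ there are $c,C>0$ such that, for all integers $n\ge1$,*
$$\theta_n(\beta)\le Ce^{-cn}\qquad\text{and}\qquad \psi^1_n(\beta)\le Ce^{-cn}.$$

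For integer $q\ge2$, consider the Potts model with Hamiltonian $-\sum J_{xy}\mathbf 1\{\sigma_x=\sigma_y\}$. The case $q=2$ is the Ising model. By the Edwards–Sokal coupling [16], $\beta_c$ is the onset of spontaneous magnetization, and the two-point function of the free state is a constant multiple of $\phi^0_{v(\beta)}(x\leftrightarrow y)$.

So for every $\beta<\beta_c$, the averaged two-point function decays exponentially and the averaged susceptibility is finite. By Borel–Cantelli, exponential decay also holds in almost every environment.

**Theorem 2.** *Let $G$ be any graph as in §1.1, let $q\ge1$ and $\#\in\{0,1\}$. If $\beta<\beta_c^\#$, then*
$$\psi_n^\#(\beta)\le\exp\big(-(\log n)^{11/10}\big)\quad\text{for all large } n.$$
*In particular, $|\mathcal C_o|$ has finite moments of all orders under $\Phi_\beta^\#$.*

**Theorem 3.** *Let $G=\mathbb Z^2$, $q\ge1$, $\rho=1$ and $Y>0$ almost surely. Suppose that, for some $\beta_{\rm sd}>0$, the variable $v_e(\beta_{\rm sd})$ has the same law as $q/v_e(\beta_{\rm sd})$. Then $\beta_c=\beta_{\rm sd}$. In particular, if the couplings equal $J_1,J_2>0$ with probability $1/2$ each, then*
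$$(e^{\beta_cJ_1}-1)(e^{\beta_cJ_2}-1)=q .$$

We do not prove exponential decay on general transitive graphs, nor a mean-field lower bound above $\beta_c$.

### 1.3 Previous results

**Without quenched disorder.** Sharpness is due to Aizenman, Barsky and Fernández [1] for the Ising model, and to Duminil-Copin, Raoufi and Tassion [12] for all $q\ge1$. Hutchcroft [17] proved the exponential tail of the cluster size. For $q=1$ and $\rho=1$ our averaged model is simply Bernoulli percolation, so that case is classical.

Panagiotis and Veitch [24] recently extended the decision-tree method of [12] to the random couplings that arise from real-valued spin models. Those couplings are in thermal equilibrium with the edges, so they are not quenched.

**With quenched disorder and $q>1$.** Above the critical temperature lies the Griffiths phase [15], in which arbitrarily large regions are locally ordered. To my knowledge, exponential decay was known only in parts of this phase or for special disorder.

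- The comparison with Bernoulli percolation of Aizenman, Chayes, Chayes and Newman [3] gives it, for bond disorder, when $\mathbb E[1-e^{-\beta J_e}]<p_c(\mathbb Z^d)$.
- Alexander, Cesi, Chayes, Maes and Martinelli [4] treat a portion of the Griffiths phase of the Ising model.
- Bertini, Cirillo and Olivieri [6] treat the planar Ising model when supercritical couplings are sufficiently rare.
- The 2026 preprints [23] treat $d=2$, $q=2$ with sufficiently weak bounded disorder. On the way to conformal invariance, they identify the critical point and obtain rapid decay of dual connections beyond it.

The formula in Theorem 3 was predicted by Fisch [13] for $q=2$ and by Kinzel and Domany [20] for general $q$, assuming that there is a single transition. Chayes and Shtengel [10] proved that the self-dual point has zero magnetization and infinite susceptibility. This left open the possibility of an interval of such points.

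The method of [12] meets two obstacles here. The averaged measure has no domain Markov property [26]. For fixed $J$, the revealment probabilities are not uniformly small, and they are correlated with the influences.

### 1.4 Method

Chebunin and Last [11] explore a cluster of the random connection model in generations. A spatial Markov property and stochastic monotonicity let them restart the exploration at any generation. A uniform bound on the expected total size then forces geometric decay of the generations.

In Section 3 we apply this idea to the *disagreements* between two coupled random-cluster configurations, one of which has a set $B$ wired. The uniform first-moment bound comes from the free energy, so it holds in every environment. The result is that, up to a small change of temperature, wiring $B$ increases connection probabilities by at most a polynomial factor.

In Section 4 we prove that a rare event with small relative influence becomes much more likely when a small deterministic set of coordinates is fixed. If cluster sizes had a slowly decaying tail, this would produce a small set whose wiring creates large clusters. Section 3 removes the wiring at little cost. Iterating gives an infinite cluster at a slightly larger $\beta$.

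## 2. Standard facts

We allow the weight $v_e=\infty$, meaning that $e$ is forced to be open. We use the following facts [16, Chapters 3 and 4].

- **(F1)** Conditioning an edge to be open or closed amounts to setting its weight to $\infty$ or $0$. Hence, given the states of some edges, the other edges follow the random-cluster measure with the induced wiring.
- **(F2)** The measures are positively associated (FKG). They increase stochastically with the weights and with the wiring.
- **(F3)** The odds $p/(1-p)$ that $e$ is open equal $v_e$ times a number in $[1/q,1]$ that does not depend on $v_e$.

Take finite sets $V_N\uparrow V$. Let $G_N^0$ be the graph induced on $V_N$. Let $G_N^1$ be obtained from $G$ by identifying all vertices outside $V_N$ and deleting loops. Then $\phi_v^\#$ is the weak limit of $\phi_{G_N^\#,v}$, and it does not depend on the sets $V_N$. The first sentence of (F1), and (F2) and (F3), pass to the limit.

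By convexity,
$$v_e(e^s\beta)\ge e^s\,v_e(\beta)\qquad(s\ge0).\tag{1}$$

**Sequential coupling.** Several random-cluster measures on the same edges can be sampled together. At each step, choose an unrevealed edge as a function of the past and draw a fresh uniform variable $U\in[0,1)$. In each configuration, open the edge if $U\ge1-p$, where $p$ is its conditional probability given the earlier states of that configuration. Each configuration has the correct law. By (F1) and (F2), larger weights and more wiring give a larger configuration.

## 3. The effect of wiring a set

**Proposition 4.** *Let $H$ be a finite graph with finite weights $v$. Let $B\subset V(H)$, $\delta\in(0,1]$ and $M>1$. Put*
$$K=1+\delta^{-1}\log q,\qquad \kappa=K\log(2q/\delta).$$
*Then, for every vertex $x$ and every $n>0$,*
$$\phi^B_{H,v}(x\leftrightarrow B)\le M^\kappa\,\phi_{H,e^{2\delta}v}(x\leftrightarrow B)+\frac{K|B|}M,\tag{2}$$
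$$\phi^B_{H,v}(|\mathcal C_B|\ge n)\le M^\kappa\sum_{y\in B}\phi_{H,e^{2\delta}v}(|\mathcal C_y|\ge n/M)+\frac{2K|B|}M.\tag{3}$$

The constants do not depend on $H$ or $v$. Besides the generation argument of [11], the proof uses the ideas of disagreement percolation [5] and sprinkling [2].

*Proof.* Couple $\omega'\sim\phi^B_{H,v}$ and $\omega\sim\phi_{H,e^\delta v}$ sequentially. We write $\mathbf P,\mathbf E$ for the coupling.

**Step 1: a first-moment bound.** We claim that, whatever rule is used to order the edges,
$$\mathbf E|\omega'\setminus\omega|\le(K-1)|B|.\tag{4}$$
We also claim that (4) holds if the law of $\omega'$ has any other wiring involving only vertices of $B$.

Wiring $B$ lowers the number of clusters by at most $|B|$. Therefore
$$\Psi(s)=\log Z^B(e^sv)-\log Z(e^sv)\in[-|B|\log q,\,0].$$
By the mean value theorem, $\Psi'(s)\le(K-1)|B|$ for some $s\in[0,\delta]$.

Add $\eta'\sim\phi^B_{H,e^sv}$ and $\eta\sim\phi_{H,e^sv}$ to the coupling, using the same order and the same uniform variables. Then $\omega'\subset\eta'$, $\eta\subset\eta'$ and $\eta\subset\omega$. Hence
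$$\mathbf E|\omega'\setminus\omega|\le\mathbf E|\eta'\setminus\eta|=\mathbf E|\eta'|-\mathbf E|\eta|=\Psi'(s).$$
This proves both claims.

**Step 2: generations.** We now choose the order. Put $\Gamma_{-1}=\emptyset$ and $B_0=B$. In stage $i\ge0$, reveal one at a time all unrevealed edges that touch a vertex known to be $\omega$-connected to $B_i$. Let $\Gamma_i$ be the union of $\Gamma_{i-1}$ and the $\omega$-clusters of the vertices of $B_i$.

At the end of stage $i$, the revealed edges are exactly those touching $\Gamma_i$. Those leaving $\Gamma_i$ are closed in $\omega$. Define
$$B_{i+1}=\{y\notin\Gamma_i:\ y\text{ is joined to }\Gamma_i\text{ by an edge of }\omega'\}.$$
If $B_{i+1}=\emptyset$, reveal the remaining edges in any order and let all later generations be empty.

Condition on the history at the start of stage $i$. The unrevealed edges form the graph $H_i$ induced on $V(H)\setminus\Gamma_{i-1}$. By (F1), on $H_i$ the configuration $\omega$ has law $\phi_{H_i,e^\delta v}$, while $\omega'$ has weights $v$ and a wiring that involves only vertices of $B_i$. The rest of the procedure is a sequential coupling of these two measures. So (4) applies to $H_i$ and $B_i$.

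Let $l>i$ and $y\in B_l$. Some edge of $\omega'\setminus\omega$ joins $y$ to $\Gamma_{l-1}$. This edge does not touch $\Gamma_{l-2}$, since otherwise $y\in B_{l-1}\subset\Gamma_{l-1}$. So it lies in $H_i$, and it joins $\Gamma_{l-1}\setminus\Gamma_{l-2}$ to $y\in\Gamma_l\setminus\Gamma_{l-1}$. Distinct pairs $(l,y)$ therefore give distinct edges. Thus
$$\sum_{l>i}\mathbf E|B_l|\le(K-1)\,\mathbf E|B_i|.$$
With $s_i=\sum_{l\ge i}\mathbf E|B_l|$, this gives $s_0\le K|B|$ and $s_{i+1}\le(1-1/K)s_i$. Taking $j=\lceil K\log M\rceil$, we get
$$\mathbf P(B_j\ne\emptyset)\le\frac{K|B|}M,\qquad \mathbf P\Big(\sum_l|B_l|>M\Big)\le\frac{K|B|}M.\tag{5}$$

**Step 3: sprinkling.** Let $\zeta$ contain each edge independently with probability $\gamma=\delta/(2q)$, independently of the coupling. Put $\tilde\omega=\omega\cup(\omega'\cap\zeta)$. We claim that $\tilde\omega$ is stochastically dominated by $\phi_{H,e^{2\delta}v}$.

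Reveal $\zeta$ in the same order as $\omega$ and $\omega'$. At a given step, let $p$ and $p'$ be the conditional probabilities that the current edge $e$ is open in $\omega$ and in $\omega'$. Let $p''$ be its probability under $\phi_{H,e^{2\delta}v}$, conditioned to agree with $\tilde\omega$ on the earlier edges.

By (F3), the odds of $p'$ are at most $v_e$, and hence at most $q$ times the odds of $p$. Since $\tilde\omega\supset\omega$, (F2) and (F3) show that the odds of $p''$ are at least $e^\delta$ times the odds of $p$. Consequently
$$p'-p\le(q-1)\,p(1-p),\qquad p''-p\ge(1-e^{-\delta})\,p(1-p)\ge\tfrac\delta2\,p(1-p).$$
So the conditional probability that $e\in\tilde\omega$ is $p+\gamma(p'-p)_+\le p''$.

For an increasing event $A$, it follows from (F2) that $\phi_{H,e^{2\delta}v}(A\mid\text{revealed states of }\tilde\omega)$ is a supermartingale. It starts at $\phi_{H,e^{2\delta}v}(A)$ and ends at $\mathbf 1_A(\tilde\omega)$. This proves the claim.

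**Step 4: conclusion.** If $B_j=\emptyset$, then $\mathcal C_B(\omega')\subset\Gamma_{j-1}$. By construction, each vertex of $\Gamma_{j-1}$ is joined to $B$ by a path in $\omega\cup\omega'$ with at most $j-1$ edges outside $\omega$. Given $(\omega,\omega')$, such a path is open in $\tilde\omega$ with probability at least $\gamma^{j-1}\ge M^{-\kappa}$. Together with (5) and Step 3, this proves (2).

Suppose in addition that $\sum_l|B_l|\le M$ and $|\mathcal C_B(\omega')|\ge n$. Then $\Gamma_{j-1}$ is a union of at most $M$ clusters of $\omega$, so one of them has at least $n/M$ vertices. With conditional probability at least $M^{-\kappa}$, this cluster is joined to $B$ in $\tilde\omega$. Now (5), Step 3 and a union bound give (3). ∎

## 4. Rare events with small influence

Consider $\{\pm1\}^{\mathcal I}$ with the uniform measure, where $\mathcal I$ is countable. Write $u=\sum_S\hat u(S)\chi_S$ for the Fourier expansion over finite sets $S$. A *spectral sample* of $u\ne0$ is a random finite set with law $\hat u(S)^2/\|u\|_2^2$. For $f$ with values in $\{0,1\}$, put
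$$I(f)=\sum_S|S|\hat f(S)^2=\frac14\sum_i\mathbf P(\text{flipping coordinate $i$ changes }f).$$

**Theorem 5.** *There is an absolute constant $C$ with the following property. Let $f:\{\pm1\}^{\mathcal I}\to\{0,1\}$ be measurable, with $\mu=\mathbf Ef>0$ and $I(f)\le k\mu$ for some $k\ge1$. Then there are a finite set $R\subset\mathcal I$ and $a\in\{\pm1\}^R$ such that*
$$|R|\le\exp(Ck^{4/5}),\qquad \mathbf E[f\mid x_R=a]\ge\exp(-Ck^{4/5}).$$

The edge-isoperimetric inequality gives density $e^{-Ck}$ with $R=\emptyset$. Friedgut's theorem [14] gives constant density with $|R|\le e^{Ck}$. We need both exponents to be sublinear in $k$ at once.

The statement is in the spirit of conjectures of Kahn and Kalai [18]. The proof combines Friedgut's argument, random restrictions as in Bourgain–Kalai [8] and Kelman–Kindler–Lifshitz–Minzer–Safra [19], and a fingerprint argument in the style of Kleitman–Winston [21].

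Bonami's inequality [22, Chapter 9] states that $\|u\|_4\le3^{\ell/2}\|u\|_2$ when $u$ has degree at most $\ell$. By duality and Hölder's inequality, every $u\in L^2$ satisfies
$$\sum_{|S|\le\ell}\hat u(S)^2\le3^\ell\|u\|_{4/3}^2\le3^\ell\,\mathbf P(u\ne0)^{1/2}\,\|u\|_2^2.\tag{6}$$

**Lemma 6.** *Let $0\ne g\in L^2$, let $\lambda>0$, and let $R$ be finite. Suppose that $\|g\mathbf 1_{|g|<\lambda}\|_2^2\le\frac14\|g\|_2^2$. Suppose also that, with probability at least $3/4$, a spectral sample of $g$ has at most $\ell$ elements outside $R$. Then, for some $a\in\{\pm1\}^R$,*
$$\mathbf P(|g|\ge\lambda\mid x_R=a)\ge9^{-\ell-2}.$$

*Proof.* Let $u=g\mathbf 1_{|g|\ge\lambda}$. Let $\Pi$ be the orthogonal projection onto the span of the $\chi_S$ with $|S\setminus R|\le\ell$. Then
$$\|\Pi u\|_2\ge\|\Pi g\|_2-\|g-u\|_2\ge\tfrac{\sqrt3-1}2\|g\|_2\ge\tfrac13\|u\|_2 .$$
Applying (6) for each fixed value of $x_R$ and averaging gives
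$$\|\Pi u\|_2^2\le3^\ell\max_a\mathbf P(u\ne0\mid x_R=a)^{1/2}\,\|u\|_2^2 .$$
Since $u\ne0$, the two bounds give the result. ∎

*Proof of Theorem 5.* After increasing $k$ by a bounded factor, we may assume that $k=r^5$ for an integer $r\ge2$. Fix $\varepsilon=10^{-3}$. All implied constants below are absolute.

For $W\subset\mathcal I$ and $z\in\{\pm1\}^{\mathcal I\setminus W}$, let $f_{W,z}=f(\cdot,z)$ be the restricted function on $\{\pm1\}^W$. For finite $T\subset W$, put
$$g_{W,T}(z)=\widehat{f_{W,z}}(T)=\sum_{S:\,S\cap W=T}\hat f(S)\,\chi_{S\setminus T}(z).$$

We choose these objects at random. Let $W$ contain each index independently with probability $r^{-3}$. Let $\mathcal S$ be an independent spectral sample of $f$, and let $T=\mathcal S\cap W$. Given $(W,\mathcal S)$, let $z$ have density proportional to $g_{W,T}^2$. Parseval's identity gives the following.

- $\mathbf P(T=T_0\mid W)=\|g_{W,T_0}\|_2^2/\mu$.
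- Given $(W,T)$, the set $\mathcal S\setminus T$ is a spectral sample of $g_{W,T}$.
- Given $(W,z)$, the set $T$ is a spectral sample of $f_{W,z}$.
- $\mathbf E|\mathcal S|\le k$ and $\mathbf E|T|\le r^2$.

**Step 1.** *There is $\lambda=e^{-O(r^4)}$ such that $\mathbf P(|g_{W,T}(z)|<\lambda)\le4\varepsilon$.*

Put $t=r^2/\varepsilon$. Each of the events $\{|T|>t\}$ and $\{\mathbf E[\,|T|\mid W,z]>t\}$ has probability at most $\varepsilon$. Fix $(W,z)$ outside the second event, and put $h=f_{W,z}$ and $m=\mathbf Eh$. Then $I(h)\le tm\le t$.

The derivative $\partial_ih=\sum_{A\ni i}\hat h(A)\chi_{A\setminus\{i\}}$ takes values in $\{0,\pm\frac12\}$. With $I_i=\|\partial_ih\|_2^2$, we thus have $\mathbf P(\partial_ih\ne0)=4I_i$ and $\sum_iI_i=I(h)$.

Define $\alpha$ by $2t\,3^t\sqrt\alpha=\varepsilon$, and let $L=\{i:I_i\ge\alpha\}$. Then $|L|\le t/\alpha$. By (6) applied to each $\partial_ih$,
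$$\sum_{|A|\le t,\ A\not\subset L}\hat h(A)^2\le\sum_{i\notin L}2\cdot3^t\,I_i^{3/2}\le\varepsilon m .$$

Put $\lambda=\varepsilon(1+t/\alpha)^{-t}=e^{-O(r^4)}$. At most $(1+t/\alpha)^t$ sets $A\subset L$ have $|A|\le t$, and $|\hat h(A)|\le m$ for every $A$. Those among them with $|\hat h(A)|<\lambda$ therefore contribute at most $\varepsilon m$ to $\sum_A\hat h(A)^2$.

Since $\|h\|_2^2=m$, adding the four errors proves Step 1.

**Step 2: a lower bound for typical $T$.** For a finite set $A$, put
$$\pi(A)=\mathbf P(A\subset\mathcal S,\ |\mathcal S|\le k/\varepsilon).$$
Call $(W,T)$ *good* if
$$\mathbf P\big(|g_{W,T}(z)|<\lambda\ \text{ or }\ |\mathcal S|>k/\varepsilon\ \big|\ W,T\big)\le\tfrac14 .$$
By Step 1 and Markov's inequality, $(W,T)$ is good with probability at least $1-20\varepsilon$.

For a good pair, Lemma 6 with $R=\emptyset$ gives $\|g_{W,T}\|_2^2\ge\lambda^29^{-k/\varepsilon-2}$. Since $\mathcal S$ is independent of $W$ and $\mu\le1$,
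$$\pi(T)\ge\frac34\cdot\frac{\|g_{W,T}\|_2^2}\mu\ge\frac34\,\lambda^2\,9^{-k/\varepsilon-2}=:\tau^r.\tag{7}$$
The number $\tau\in(0,1)$ so defined satisfies $\tau=e^{-O(r^4)}$.

**Step 3: $T$ locates most of $\mathcal S$.** If $\pi(A)>0$, put
$$N(A)=\{i:\pi(A\cup\{i\})\ge\tau\,\pi(A)\}.$$
Otherwise put $N(A)=\emptyset$. Since $\sum_i\pi(A\cup\{i\})\le(k/\varepsilon)\,\pi(A)$, we have $|N(A)|\le k/(\varepsilon\tau)$.

Let $N^*(T)=\bigcup_{A\subset T}N(A)$ and $\ell=2r^4\log(1/\varepsilon)$. We claim that
$$\mathbf P\big(|\mathcal S\setminus N^*(T)|>\ell,\ \ \pi(T)\ge\tau^r\big)\le2\varepsilon.\tag{8}$$

Condition on $\mathcal S$. Realize $W$ as the union of i.i.d. Bernoulli subsets $W_1,\dots,W_{2r}$ of $\mathcal I$. Their common density is at least $1/(2r^4)$.

Start with $A_0=\emptyset$. In round $s$, if $W_s$ meets $\mathcal S\setminus N(A_{s-1})$, obtain $A_s$ by adding to $A_{s-1}$ the first element of this intersection. Otherwise put $A_s=A_{s-1}$. Call the round a *miss* if nothing is added although $|\mathcal S\setminus N(A_{s-1})|>\ell$.

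Each round is a miss with probability at most $e^{-\ell/(2r^4)}=\varepsilon$. So the probability of $r$ or more misses is at most $2\varepsilon$.

Every $A_s$ is contained in $T$. On the event in (8), it therefore satisfies $\pi(A_s)>0$ and $|\mathcal S\setminus N(A_s)|>\ell$. Each round that is not a miss then has $\pi(A_s)<\tau\,\pi(A_{s-1})$. Since $\pi(A_{2r})\ge\pi(T)\ge\tau^r$, there are fewer than $r$ such rounds, and hence more than $r$ misses. This proves (8).

**Step 4: conclusion.** By (7) and (8), $\mathbf P(|\mathcal S\setminus N^*(T)|>\ell)\le22\varepsilon$. So, with probability at least $1-(20+1+88)\varepsilon>0$, the pair $(W,T)$ is good, has $|T|\le t$, and satisfies
$$\mathbf P\big(|\mathcal S\setminus N^*(T)|>\ell\ \big|\ W,T\big)\le\tfrac14 .$$
Fix such a pair and let $R=N^*(T)\setminus W$. Then $|R|\le2^tk/(\varepsilon\tau)=e^{O(r^4)}$.

Lemma 6 applies to $g_{W,T}$, $R$ and $\ell$. Since $|g_{W,T}(z)|\le\mathbf Ef_{W,z}$ for every $z$, the resulting $a$ satisfies
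$$\mathbf E[f\mid x_R=a]\ge\lambda\,9^{-\ell-2}=e^{-O(r^4)}.\qquad∎$$

We need a version for continuous variables. For a function $f$ on $[0,1)^{\mathcal I}$ and a finite set $R$, let $f^R$ and $f_R$ be the supremum and infimum of $f$ over all values of the coordinates in $R$.

**Corollary 7.** *Equip $[0,1)^{\mathcal I}$ with the product Lebesgue measure. Let $f:[0,1)^{\mathcal I}\to\{0,1\}$ be Borel and nondecreasing in each coordinate, with $\mathbf Ef>0$. Suppose that $k\ge1$ and*
$$\sum_i\mathbf E\big[f^{\{i\}}-f_{\{i\}}\big]\le k\,\mathbf Ef .$$
*Then some set $R$ with $|R|\le\exp(Ck^{4/5})$ satisfies $\mathbf Ef^R\ge\exp(-Ck^{4/5})$.*

*Proof.* As in [7], regard $f$ as a function of the binary digits of the coordinates. Flipping digit $l\ge1$ of coordinate $i$ keeps that coordinate in the same dyadic interval of length $2^{1-l}$. With the other coordinates fixed, $f$ is nonconstant on at most one such interval, and on none if $f^{\{i\}}=f_{\{i\}}$. Summing over $l$ and $i$ gives $I(f)\le\frac k2\,\mathbf Ef$.

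Apply Theorem 5, and let $R$ be the set of coordinates in which some digit has been fixed. ∎

## 5. Proof of Theorem 2

Fix $\#$ and drop it from the notation.

**Proposition 8.** *For every compact interval $\mathcal K\subset(0,\infty)$ there is $D_0\ge1$ with the following property. Let $D\ge D_0$, $\delta=D^{-1/20}$, $\beta\in\mathcal K$ and $n>0$. Then*
$$\psi_n(\beta)\ge e^{-D}\quad\Longrightarrow\quad\psi_{n\exp(-D^{9/10})}(e^{3\delta}\beta)\ge e^{-D/2}.$$

*Proof.* Constants may depend on $\mathcal K$, $\Delta$, $q$ and the law of the disorder, but not on $n$, $D$ or $\beta$. Let $A=\{|\mathcal C_o|\ge n\}$. This is an increasing event that depends on finitely many edges. Write $\operatorname{Cov}_b$ for covariance under $\phi_{v(b)}$, and put
$$\Sigma(b)=\sum_{e\in E}\mathbb E\operatorname{Cov}_b(\mathbf 1_A,\omega_e),$$
where $\omega_e$ is the indicator that $e$ is open. All the covariances are nonnegative.

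**Step 1: choosing a temperature.** In finite volume and for fixed $J$,
$$b\,\frac{d}{db}\phi_{v(b)}(A)=\sum_{e:\,J_e>0}\frac{bJ_e}{1-e^{-bJ_e}}\operatorname{Cov}_b(\mathbf 1_A,\omega_e)\ge\sum_e\operatorname{Cov}_b(\mathbf 1_A,\omega_e).$$
Integrate, pass to infinite volume by Fatou's lemma, and average over $J$. For $b_1<b_2$ this gives
$$\int_{b_1}^{b_2}\Sigma(b)\,\frac{db}b\le\psi_n(b_2)-\psi_n(b_1).$$
Split $[\beta,e^\delta\beta]$ into $\lceil D\rceil$ intervals of equal logarithmic length. Since $\psi_n(\beta)\ge e^{-D}$, one of them, say $[b_1,b_2]$, has $\psi_n(b_2)\le e\,\psi_n(b_1)$. It therefore contains a point $b$ with
$$\Sigma(b)\le C(D/\delta)\,\psi_n(b).\tag{9}$$
Fix this $b$.

**Step 2: encoding by independent variables.** Take independent uniform variables $X_x,X_e,U_e$ in $[0,1)$, for $x\in V$ and $e\in E$. Put
$$\xi_x=\mathbf 1\{X_x\ge1-\rho\},\qquad Y_e=\inf\{y\ge0:\mathbb P(Y\le y)>X_e\}.$$
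Fix an enumeration of $E$. For any weights $v$, let $\omega(v,U)$ be the sequential sample of $\phi_v$ in this order, using $U_e$ at the edge $e$. The conditional probabilities are defined through (F1).

By (F2), $\omega(v,U)$ is nondecreasing in $v$ and in $U$. It does not depend on $U_e$ when $v_e\in\{0,\infty\}$. Hence
$$f=\mathbf 1_A\big(\omega(v(b),U)\big)$$
is a nondecreasing Borel function of the uniform variables, and $\mathbf Ef=\psi_n(b)$.

For finite $F\subset E$, let $v^{F,+}$ and $v^{F,-}$ be obtained from $v(b)$ by setting the weights on $F$ to $\infty$ and to $0$. If the weights and the variables $U_e$ are changed only on $F$, the sample stays between $\omega(v^{F,-},U)$ and $\omega(v^{F,+},U)$.

**Step 3: bounding the influences.** For $x\in V$, put
$$F_x=\{xy\in E:\xi_y=1\},\qquad \iota_x=\phi_{v^{F_x,+}}(A)-\phi_{v^{F_x,-}}(A).$$
An edge at $x$ that is not in $F_x$ has weight zero, whatever the values of $X_x$ and $(X_e)_{e\ni x}$. By Step 2, each of the $1+2\Delta$ coordinates $i$ among $X_x$ and $(X_e,U_e)_{e\ni x}$ therefore satisfies
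$$\mathbf E[f^{\{i\}}-f_{\{i\}}]\le\mathbb E\,\iota_x .$$
Moreover, $\iota_x$ is independent of $\xi_x$ and $(Y_e)_{e\ni x}$.

Choose $0<y_1<y_2<\infty$ with $\mathbb P(y_1\le Y\le y_2)>0$. Let $\mathcal E_x$ be the event that $\xi_x=1$ and $Y_e\in[y_1,y_2]$ for all $e\ni x$. It has a fixed positive probability and is independent of $\iota_x$. On $\mathcal E_x$, by (F1) and (F3), each configuration of $F_x$ has $\phi_{v(b)}$-probability at least some $c>0$.

If $F_x=\emptyset$, then $\iota_x=0$. Otherwise let $O$ be the event that all edges of $F_x$ are open, and $O'$ the event that at least one is open. On $\mathcal E_x$,
$$\iota_x=\frac{\operatorname{Cov}_b(\mathbf 1_A,\mathbf 1_O)}{\phi_{v(b)}(O)}+\frac{\operatorname{Cov}_b(\mathbf 1_A,\mathbf 1_{O'})}{1-\phi_{v(b)}(O')}\le\frac2c\sum_{e\ni x}\operatorname{Cov}_b(\mathbf 1_A,\omega_e).$$
The inequality follows from FKG, because $\sum_{e\in F_x}\omega_e-\mathbf 1_O$ and $\sum_{e\in F_x}\omega_e-\mathbf 1_{O'}$ are increasing.

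Now use $\mathbb E\,\iota_x=\mathbb E[\iota_x\mathbf 1_{\mathcal E_x}]/\mathbb P(\mathcal E_x)$, sum over $x$, and apply (9). We obtain
$$\sum_i\mathbf E[f^{\{i\}}-f_{\{i\}}]\le C\,\Sigma(b)\le CD^{21/20}\,\mathbf Ef .$$

**Step 4: wiring a set and removing the wiring.** Apply Corollary 7 with $k=CD^{21/20}$. It gives a deterministic set $R$ of coordinates.

Let $F$ consist of the edges $e$ with $X_e$ or $U_e$ in $R$, together with all edges at vertices $x$ with $X_x$ in $R$. Let $B$ consist of $o$ and the endpoints of the edges of $F$. By Step 2, $f^R\le\mathbf 1_A(\omega(v^{F,+},U))$. Hence, with $L=CD^{21/25}$ for a suitable $C$,
$$|B|\le e^L,\qquad \mathbb E\,\phi_{v^{F,+}}(A)\ge e^{-L}.$$

The set $\mathcal C_B$ contains $\mathcal C_o$, and it does not depend on the states of the edges of $F$. So for $H=G_N^\#$ with $N$ large, (F1) and (F2) give
$$\phi_{H,v^{F,+}}(A)\le\phi^B_{H,v(b)}(|\mathcal C_B|\ge n).$$
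Apply (3) with $M=4Ke^{2L}$, and use (1) and $b\le e^\delta\beta$. Then let $N\to\infty$ and average over $J$. Since $B$ is deterministic and $G$ is transitive, we get
$$e^{-L}\le M^\kappa e^L\,\psi_{n/M}(e^{3\delta}\beta)+\tfrac12e^{-L}.$$

Here $\log M=O(D^{0.84})$ and $\kappa=O(D^{0.05}\log D)$. For large $D$ we therefore have $M\le\exp(D^{9/10})$ and
$$\psi_{n/M}(e^{3\delta}\beta)\ge\tfrac12e^{-2L}M^{-\kappa}\ge\exp(-CD^{0.89}\log D)\ge e^{-D/2}.\qquad∎$$

*Proof of Theorem 2.* Suppose that $\psi_n(\beta)\ge\exp(-(\log n)^{11/10})$ for arbitrarily large $n$. We show that $\beta\ge\beta_c$.

Fix $\eta\in(0,1)$ and let $\mathcal K=[\beta,e\beta]$. Choose $D_*\ge D_0$ so large that
$$3\sum_{i\ge1}(2^iD_*)^{-1/20}\le\eta .$$
For a large $n$ as above, let $m$ be the least integer with $2^mD_*\ge(\log n)^{11/10}$. Apply Proposition 8 successively with $D=2^mD_*,\,2^{m-1}D_*,\dots,2D_*$. The inverse temperature stays in $[\beta,e^\eta\beta]$ throughout. We obtain $\psi_{n'}(e^\eta\beta)\ge e^{-D_*}$, where
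$$\log n'=\log n-\sum_{i=1}^m(2^iD_*)^{9/10}=\log n-O\big((\log n)^{99/100}\big).$$
As $n\to\infty$, also $n'\to\infty$. Hence $\Phi_{e^\eta\beta}(|\mathcal C_o|=\infty)\ge e^{-D_*}>0$. Since $\eta$ was arbitrary, $\beta\ge\beta_c$. ∎

## 6. Proof of Theorem 1

**From free to wired boundary conditions.** Let $\beta<\beta_c^0$, and choose $\delta\in(0,1]$ with $e^{2\delta}\beta<\beta_c^0$. Apply (2) with $H=\Lambda_n$, $B=\partial\Lambda_n$, $x=0$ and $M=n^{3d}$. The free measure on $\Lambda_n$ is dominated by the free infinite-volume measure. Using (1) and averaging over $J$, we get
$$\theta_n(\beta)\le n^{3d\kappa}\,\psi_n^0(e^{2\delta}\beta)+O(n^{-2d}).$$
By Theorem 2,
$$n^d\,\theta_n(\beta)\longrightarrow0.\tag{10}$$
Since $\Phi^1_\beta(|\mathcal C_0|=\infty)\le\theta_n(\beta)$, this shows that $\beta_c^1\ge\beta_c^0$. The reverse inequality follows from (F2).

**Coarse graining.** The remaining argument is standard. By (10), we can fix $n$ so that $\varepsilon=n^d\theta_n(\beta)$ satisfies $(2d)^2\varepsilon^{1/5^d}\le e^{-1}$.

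The *block* of $x\in\mathbb Z^d$ is $nx+\{0,\dots,n-1\}^d$. Call $x$ *bad* if its block contains a vertex $y$ with $y\leftrightarrow y+\partial\Lambda_n$. This event depends only on the edges of $Q_x=nx+\Lambda_{2n}$.

Work in a wired box that contains $Q_x$. Given $J$ and the edges outside $Q_x$, (F1) and (F2) bound the probability that $x$ is bad by
$$P_x=\sum_{y\text{ in the block of }x}\phi^{\,y+\partial\Lambda_n}_{y+\Lambda_n,\,v(\beta)}(y\leftrightarrow y+\partial\Lambda_n).$$
The variable $P_x$ depends only on the disorder in $Q_x$, and $\mathbb EP_x=\varepsilon$.

Distinct points that are congruent modulo $5\mathbb Z^d$ have disjoint boxes $Q_x$, and hence independent variables $P_x$. So $s$ such points are all bad with averaged probability at most $\varepsilon^s$.

Let $\mathcal A_m$ be the event that some connected set of $m$ bad points contains $0$. There are at most $(2d)^{2m}$ connected sets of size $m$ containing $0$. Each of them has at least $m/5^d$ points in one congruence class. Therefore, for $N\ge(m+1)n$,
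$$\mathbb E\,\phi^{\partial\Lambda_N}_{\Lambda_N,v(\beta)}(\mathcal A_m)\le(2d)^{2m}\varepsilon^{m/5^d}\le e^{-m}.$$
Letting $N\to\infty$ also gives $\Phi_\beta^1(\mathcal A_m)\le e^{-m}$.

If $N\ge(m+1)n$ and an open path joins $0$ to $\partial\Lambda_N$, then the first $m$ blocks visited by the path are bad. Hence $\theta_N(\beta)\le e^{-m}$.

If $|\mathcal C_0|>m(2n+1)^d$, then $\mathcal C_0$ fits in no translate of $\Lambda_n$, so every block it meets is bad. It meets at least $m$ blocks, and these form a connected set containing the block of $0$. Hence $\Phi^1_\beta(|\mathcal C_0|>m(2n+1)^d)\le e^{-m}$.

Both bounds of Theorem 1 follow. ∎

## 7. Proof of Theorem 3

Write $\Phi^\#=\Phi^\#_{\beta_{\rm sd}}$. By planar duality [16, Chapter 6], the dual of a sample of $\phi_v^1$ has the free measure with weights $q/v_e$. By the hypothesis, the dual of a sample of $\Phi^1$ therefore has law $\Phi^0$, after the dual lattice is identified with $\mathbb Z^2$. Both averaged measures are invariant under the symmetries of the lattice.

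**Proof that $\beta_c\le\beta_{\rm sd}$.** Let $H_n$ be the event that $[0,n+1]\times[0,n]$ has an open horizontal crossing. Duality gives $\Phi^1(H_n)+\Phi^0(H_n)=1$. Since $\Phi^1$ dominates $\Phi^0$,
$$\tfrac12\le\Phi^1(H_n)\le(n+1)\,\psi_n^1(\beta_{\rm sd}).$$
By Theorem 1, this is impossible if $\beta_{\rm sd}<\beta_c$.

**Proof that $\beta_c\ge\beta_{\rm sd}$.** This direction is essentially known [10], and we include it for completeness. We use two published results.

- *Uniqueness* (Burton and Keane [9]). Consider a translation-invariant bond percolation on $\mathbb Z^2$. Suppose that the conditional probability that an edge is open, given all other edges, lies in $(0,1)$ almost surely. Then there is almost surely at most one infinite cluster.
- *Non-coexistence* (Zhang's argument; see Sheffield [25] and [12] for this form). No translation-invariant, positively associated bond percolation on $\mathbb Z^2$ has almost surely both a unique infinite cluster and a unique infinite dual cluster.

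Since $0<v_e<\infty$, (F3) shows that the first result applies to $\Phi^1$ and to $\Phi^0$. The measure $\Phi^1$ is positively associated, by FKG for fixed $J$ followed by Harris' inequality in $J$.

The measure $\Phi^1$ is also mixing. Indeed, let $A,A'$ be increasing events that depend on the edges of $\Lambda_n$, and let $A'_x$ be the translate of $A'$ by $x$. For $\|x\|_\infty>2n$,
$$\Phi^1(A)\,\Phi^1(A')\le\Phi^1(A\cap A'_x)\le\mathbb E\,\phi^{\partial\Lambda_n}_{\Lambda_n,v}(A)\cdot\mathbb E\,\phi^{\partial\Lambda_n}_{\Lambda_n,v}(A').$$
The right side tends to the left side as $n\to\infty$.

Suppose that $\beta_{\rm sd}>\beta_c=\beta_c^0=\beta_c^1$. Under $\Phi^1$, an infinite cluster and an infinite dual cluster then each exist with positive probability. By mixing, both exist almost surely. Both are unique, which contradicts non-coexistence.

Finally, in the two-valued case, the equation $(e^{\beta J_1}-1)(e^{\beta J_2}-1)=q$ has a unique positive solution. At that solution the map $v\mapsto q/v$ exchanges the two equally likely weights, so the hypothesis of the theorem holds. ∎
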